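\documentclass[reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\He}{\mathcal{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Sy}{\mathfrak{S}}
\newcommand{\We}{\mathsf{W}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\Vect}{\mathrm{Vec}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\tr}{tr}
\theoremstyle{definition}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
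\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Categorification of Kirillov--Reshetikhin modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We show that every Kirillov--Reshetikhin module of type $A_n^{(1)}$ ($n\geq 2$), $D_n^{(1)}$ or $E_n^{(1)}$ is the Grothendieck group of a 2-representation of the full affine Kac--Moody 2-category on the projective modules over a finite-dimensional graded algebra. The 2-representation is induced from a fiber functor determined by a regular nilpotent matrix. As an application, all of these modules have positive bases, and there are connected affine crystals with their characters.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
In this paper, we attach a finite-dimensional graded algebra $A^{r,\ell}$ to each Kirillov--Reshetikhin module $W^{r,\ell}$ of untwisted simply-laced affine type and rank at least two. The affine Kac--Moody 2-category acts on the projective $A^{r,\ell}$-modules, and the Grothendieck group of this 2-representation is $W^{r,\ell}$. One construction covers all nodes $r$, all $\ell\geq1$ and all of these types, including $E_7^{(1)}$ and $E_8^{(1)}$. The simple $A^{r,\ell}$-modules form an affine crystal with the character of $W^{r,\ell}$.

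\subsection{Kirillov--Reshetikhin modules}
Let $\g$ be a simple Lie algebra. The Kirillov--Reshetikhin (KR) modules are the finite-dimensional simple modules over the quantum loop algebra $U_q(L\g)$ whose Drinfeld roots form one $q$-string at one node. Their characters solve the $Q$-system \cite{Nak}, and their limits as $\ell\to\infty$ give the prefundamental representations \cite{HJ}. It is conjectured in \cite{HKOTY} that they have crystal bases. This is known for $\ell=1$ \cite{Ka02}, in nonexceptional types \cite{OS}, and at certain nodes of the exceptional types \cite{BS,NS}. To our knowledge, it is open at the remaining nodes of $E_7^{(1)}$ and $E_8^{(1)}$.

The integrable highest weight modules of a quantum Kac--Moody algebra are categorified by cyclotomic quotients of Khovanov--Lauda--Rouquier (KLR) algebras \cite{KK,We17}. This method does not apply to $W^{r,\ell}$. The module has level zero, so no vector is killed by all the affine Chevalley generators $E_i$. It also has no grading by the null root $\delta$, whereas all morphisms in the KLR category preserve that grading. A categorification must therefore contain morphisms that are not given by KLR diagrams.

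Qunell approached this problem through the quantum boson relations. In \cite{Q1}, he builds an action of the positive half of categorified affine $\mathfrak{sl}_{n+1}$ from induction and restriction functors on KLR modules of finite type, and he relates it to prefundamental representations. In \cite{Q2}, he constructs the quantum boson category that governs these functors, and he states the expectation that the affine action comes from a functor into its homotopy category. Those affine actions are in type $A$, involve only the positive half, and have infinite-dimensional Grothendieck groups.

Other level zero categorifications are known in special cases. Zigzag algebras categorify the adjoint representation of $\g$ \cite{HK}. In type $A$, there are affine actions on categories of coherent sheaves \cite{CK}, and there is an evaluation 2-functor for $\mathfrak{sl}_3$ \cite{MMV}. Varagnolo and Vasserot realize KR modules in the critical $K$-theory of quiver varieties with potential, with the quantum loop algebra acting through its Drinfeld generators \cite{VV}. We know of no earlier 2-representation of the affine Kac--Moody 2-category that categorifies a general KR module.

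\subsection{Main results}
We build our category in three steps. Put $\lambda=\ell\varpi_r$, and let $\U$ be the affine Kac--Moody 2-category at level zero. First, we form a quotient $\U^\lambda$ of $\U$ by killing the weights outside the convex hull of the Weyl group orbit of $\lambda$, together with one central series of bubbles. We prove in Theorem \ref{thm:nondeg} that this quotient does not collapse: the endomorphisms of $\1_\lambda$ are the symmetric polynomials in $\ell$ variables.

Second, we study the monoidal category $\He=\1_\lambda\U^\lambda\1_\lambda$. The results of Kleshchev and Muth on imaginary strata of KLR algebras \cite{KM17,KM19} show that $\He$ is controlled by a single object $V$ with an endomorphism $z$. Our first main result is Theorem \ref{thm:fiber}.

\begin{thm*}
There is a monoidal functor $M$ from $\He$ to finite-dimensional graded vector spaces with $M(V)=\C[z]/(z^\ell)$.
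\end{thm*}

Third, we define a category $\W^{r,\ell}$ whose objects are symbols $Xv$, for 1-morphisms $X$ with source $\lambda$, and whose morphisms are
\[\Hom(Xv,Yv)=M(X^*Y).\]
Here $X^*$ is the right adjoint of $X$. This formula has the same shape as the bilinear form on the quantum boson algebra used in \cite{Q2}, where one dualizes the first argument, multiplies, and projects to the scalars. The functor $M$ takes the place of that projection, and it supplies the morphisms that do not preserve $\delta$. Our second main result is Theorem \ref{thm:main}.

\begin{thm*}
Let $\g$ be simply-laced of rank at least two. For every node $r$ and every $\ell\geq1$, the category $\W^{r,\ell}$ is a 2-representation of $\U$. It is equivalent to the category of finitely generated graded projective modules over a finite-dimensional graded algebra $A^{r,\ell}$. After extending scalars, $K_0(\W^{r,\ell})$ is isomorphic to a KR module $W^{r,\ell}$ over $U_q(L\g)$.
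\end{thm*}

The choice of $M$ was suggested by an analogy. The extremal weight module of weight $\lambda$ has a commuting action of the representation ring of $GL_\ell$ \cite{Ka02,BN}. Accordingly, $\He$ resembles the derived Satake category of $GL_\ell$, and $M$ resembles its cohomology functor, which is evaluation at a regular nilpotent \cite{Gi,BF}. The proofs do not use this analogy.

Our third main result is Theorem \ref{thm:crystal}.

\begin{thm*}
The module $W^{r,\ell}$ has a basis in which all divided powers of all the affine Chevalley generators have matrix entries in $\N[q,q^{-1}]$. The simple $A^{r,\ell}$-modules form a connected affine crystal. Its restriction to any proper subdiagram of the affine Dynkin diagram is the crystal of the corresponding restriction of $W^{r,\ell}$.
\end{thm*}

This produces, in all of our types, a crystal with the local structure predicted by \cite{HKOTY}. We do not prove that it comes from a crystal lattice at $q=0$, so the conjecture of \cite{HKOTY} is not settled in its original form. We also do not treat non-simply-laced types or the limit $\ell\to\infty$.

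\subsection{Organization}
Section \ref{sec:back} fixes notation and states the results that we quote. In Subsections \ref{subsec:inter} and \ref{subsec:nondeg}, we define $\U^\lambda$ and compute the endomorphisms of $\1_\lambda$. In Subsections \ref{subsec:H} and \ref{subsec:fiber}, we describe $\He$ and construct $M$. In Subsection \ref{subsec:W}, we define $\W^{r,\ell}$, and in Subsection \ref{subsec:K0}, we identify its Grothendieck group. Section \ref{sec:bases} contains the applications to bases and crystals.

\section{Background}\label{sec:back}
\subsection{General notation}
Our categories are $\C$-linear, graded and additive. We pass to the idempotent completion whenever we form a quotient or extend scalars. The symbol $\Hom$ denotes the graded space of morphisms of all degrees, and $X\cong Y$ means that $X$ and $Y$ are isomorphic up to a shift. For a class $\mathcal S$ of objects, $\add\mathcal S$ consists of the summands of finite sums of shifts of objects of $\mathcal S$. We write monoidal products by concatenation, and $\Vect$ for the category of finite-dimensional graded vector spaces.

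Suppose that the Hom spaces of $\mathcal C$ are bounded below and finite-dimensional in each degree. Then $\mathcal C$ is Krull--Schmidt, and its split Grothendieck group $K_0(\mathcal C)$ is free over $\Z[q,q^{-1}]$ on the indecomposables up to shift. We write $G(\mathcal C)$ for the complex vector space obtained by setting $q=1$. A nonzero object has a nonzero class in $G(\mathcal C)$.

\subsection{Loop algebras and quantum loop algebras}
Let $\g$ be a simple Lie algebra of type $ADE$ and rank at least two. Let $I$ be its set of nodes, $P$ its weight lattice, $Q_+$ the monoid spanned by the simple roots $\alpha_i$, and $\We$ the Weyl group. Roots have square length $2$. Let $\theta=\sum_{i\in I}c_i\alpha_i$ be the highest root. Put $\hat I=I\sqcup\{0\}$, $\alpha_0=-\theta$ and $c_0=1$. For $i,j\in\hat I$ and $\mu\in P$, put
\[a_{ij}=(\alpha_i,\alpha_j),\qquad \mu_i=(\alpha_i,\mu),\qquad s_i\mu=\mu-\mu_i\alpha_i.\]
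We write $\Pi(\mu)$ for the set of weights in the convex hull of $\We\mu$.

A word $\ba=(a_1,\dots,a_m)$ in $\hat I$ has a \emph{content} $\sum_ka_k\in\N[\hat I]$ and a \emph{weight} $\sum_k\alpha_{a_k}\in P$. The weight is zero exactly when the content is a multiple of $\delta=\sum_{i\in\hat I}c_i\,i$.

The loop algebra $L\g=\g[t,t^{-1}]$ has Chevalley generators $e_i,f_i$ for $i\in\hat I$, with $e_0\in\g_{-\theta}\otimes t$. We define $U_q(L\g)$ over an algebraic closure $\mathbb F$ of $\C(q)$. For $r\in I$ and $\ell\geq1$, the \emph{KR module} $W^{r,\ell}$ is the simple module of type 1 with Drinfeld polynomial $\prod_{k=0}^{\ell-1}(1-aq^{2k}u)$ at the node $r$ and $1$ at the other nodes. Changing $a\in\mathbb F^\times$ twists the module by an automorphism, so we omit $a$ from the notation.

\begin{prop}\label{prop:KR}
Let $\lambda=\ell\varpi_r$.
\begin{enumerate}
\item A finite-dimensional simple $U_q(L\g)$-module of type 1 and highest weight $\lambda$ is a KR module if its weight space of weight $\lambda-\alpha_r$ has dimension at most one.
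\item Let $G$ be a $\g[t]$-module generated by a vector $\xi$ of weight $\lambda$ such that
\[\mathfrak n^+[t]\xi=0,\qquad (\mathfrak h\otimes t\C[t])\xi=0,\qquad f_i^{\lambda_i+1}\xi=0\ \ (i\in I),\qquad (f_r\otimes t)\xi=0.\]
Then $\dim G\leq\dim W^{r,\ell}$.
\end{enumerate}
\end{prop}
For (1), restrict to the copy of $U_q(L\mathfrak{sl}_2)$ at the node $r$. By \cite{CP}, a simple module whose Drinfeld roots form $m$ strings in general position has dimension $m$ in its second highest weight. For (2), the universal such module is Chari's KR module for the current algebra \cite{Ch}. Its dimension is that of $W^{r,\ell}$, since both are given by the same fermionic formula \cite{AK,DK,Nak}.

\begin{defn}
Let $\xi$ be a vector of weight $\mu$ in an $L\g$-module. If $\mu_i\geq0$, we call $\xi$ \emph{$i$-extremal} when $e_i\xi=f_i^{\mu_i+1}\xi=0$, and we put $\Theta_i\xi=f_i^{(\mu_i)}\xi$. If $\mu_i\leq0$, we use the same definitions with $e_i$ and $f_i$ exchanged and $\mu_i$ replaced by $-\mu_i$. We call $\xi$ \emph{extremal} if every vector $\Theta_{i_m}\cdots\Theta_{i_1}\xi$ is $j$-extremal for every $j\in\hat I$.
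\end{defn}

The following is the classical case of a theorem of Kashiwara \cite{Ka02}.

\begin{lem}\label{lem:hull}
If $\xi$ is extremal of weight $\mu$, then all weights of $U(L\g)\xi$ lie in $\Pi(\mu)$.
\end{lem}
\begin{proof}
The $e_i$ and $f_i$ act nilpotently on $\xi$, hence locally nilpotently on $U(L\g)\xi$. So the operators $\tilde s_i=\exp(e_i)\exp(-f_i)\exp(e_i)$ act, and $\tilde s_i^{\pm1}$ agrees with $\Theta_i$ up to sign on $i$-extremal vectors. We may therefore assume that $\mu$ is dominant. Let $\alpha$ be a positive root of $\g$, and let $n\in\Z$. The real root vector $e_\alpha\otimes t^n$ is proportional to $\tilde w(e_j)$ for some $j\in\hat I$ and some product $\tilde w$ of the $\tilde s_i$. The vector $\tilde w^{-1}\xi$ is $j$-extremal, and its weight $\mu'$ has $\mu'_j=(\alpha,\mu)\geq0$. So $e_j$ kills it, and $e_\alpha\otimes t^n$ kills $\xi$. By the PBW theorem, the weights lie in $\mu-Q_+$. They also form a $\We$-stable set.
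\end{proof}

\subsection{The Kac--Moody 2-category}\label{subsec:KM}
For $a_{ij}=-1$, choose signs $\epsilon_{ij}=-\epsilon_{ji}$ and put $Q_{ij}(u,u')=\epsilon_{ij}(u-u')$. For $a_{ij}=0$, put $Q_{ij}=1$. Let $\U$ be the Kac--Moody 2-category of Khovanov--Lauda and Rouquier \cite{KL,Ro,CL,Br} for $\hat I$ with these parameters and with object set $P$. Its generating 1-morphisms are $E_i\1_\mu:\mu\to\mu+\alpha_i$ and $F_i\1_\mu:\mu\to\mu-\alpha_i$. We denote dots by $x$. For a word $\ba$, we call $E_\ba=E_{a_m}\cdots E_{a_1}$ an \emph{$E$-word}. We use the following properties.

\begin{enumerate}
\item[(U1)] The 1-morphisms $E_i$ and $F_i$ are biadjoint up to shifts, and dots slide through both adjunctions. We have $E_iF_j\cong F_jE_i$ for $i\neq j$. One of $E_iF_i\1_\mu$ and $F_iE_i\1_\mu$ is the direct sum of the other and $|\mu_i|$ shifts of $\1_\mu$. For a 2-representation $\mathcal C$, the algebra $U_q(L\g)$ acts on $\mathbb F\otimes K_0(\mathcal C)$, and $L\g$ acts on $G(\mathcal C)$.

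\item[(U2)] The ring $\End(\1_\mu)$ is freely generated, as a commutative algebra, by the non-leading coefficients of series
\[\B_i(u)\in u^{\mu_i}+u^{\mu_i-1}\End(\1_\mu)[[u^{-1}]],\qquad i\in\hat I.\]
For $n\geq0$, the coefficient of $u^{-n-1}$ in $\B_i(u)$ is, up to a nonzero scalar, the bubble $\1_\mu\to F_iE_i\1_\mu\to\1_\mu$ with $n$ dots. The same coefficient of $\B_i(u)^{-1}$ is the bubble $\1_\mu\to E_iF_i\1_\mu\to\1_\mu$ with $n$ dots.

\item[(U3)] Hom spaces are bounded below and finite-dimensional in each degree. The space $\Hom(E_\ba\1_\mu,E_\bb\1_\mu)$ is zero unless $\ba$ and $\bb$ have the same content, and it is spanned over $\End(\1_\mu)$ by elements of the KLR algebra. The same holds for words in the $F_i$.

\item[(U4)] The series $\B_i(u)$ placed to the left of $E_j$ equals $(u-x)^{a_{ij}}$ times the series $\B_i(u)$ placed to its right. For $F_j$, the factor is $(u-x)^{-a_{ij}}$.

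\item[(U5)] Let $Y$ be an object of weight $\mu$ in a 2-representation, with $n=\mu_i\geq0$ and $E_iY=0$. Then $\B_i(u)$ acts on $Y$ as a polynomial. On $F_i^mY$, this polynomial is divisible by $(u-x_1)\cdots(u-x_m)$. In particular, $F_i^{n+1}Y=0$. Moreover, $E_i^{(n-m)}F_i^{(n)}Y\cong F_i^{(m)}Y$ for $0\leq m\leq n$. The same holds after exchanging $E_i$ with $F_i$, $\B_i$ with $\B_i^{-1}$, and $\mu_i$ with $-\mu_i$.
\end{enumerate}

The freeness in (U2) is Webster's nondegeneracy theorem \cite[Theorem A]{We16}. The other statements are standard; see \cite{KL,Ro,Br}, and see \cite{BSW} for the formulation in terms of series. The divisibility in (U5) follows from the curl relation, which gives $\B_i(x)=0$ on $F_iY$, by taking divided differences.

We write $\Theta_i\1_\mu$ for $F_i^{(\mu_i)}\1_\mu$ if $\mu_i\geq0$, and for $E_i^{(-\mu_i)}\1_\mu$ if $\mu_i\leq0$. An object $Y$ of weight $\mu$ is \emph{$i$-extremal} if $\mu_i\geq0$ and $E_iY=0$, or if $\mu_i\leq0$ and $F_iY=0$. In that case its class is $i$-extremal and $\Theta_i\Theta_iY\cong Y$, by (U5).

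\subsection{KLR algebras of content \texorpdfstring{$n\delta$}{n delta}}
Let $R(n\delta)$ be the KLR algebra of content $n\delta$, with idempotents $e(\ba)$. Call $\ba$ \emph{bad} if one of its initial segments has weight in $Q_+\setminus\{0\}$. Let $C_n$ be the quotient of $R(n\delta)$ by the ideal generated by the $e(\ba)$ with $\ba$ bad.

This is the imaginary semicuspidal algebra of \cite{KM17,KM19} for a balanced convex preorder. Indeed, a bad word is not semicuspidal. Conversely, by the classification of simple modules by root partitions \cite{Kl}, a simple module that is not semicuspidal has a bad word in its character. So the two defining ideals are generated by idempotents and kill the same simple modules, and therefore they coincide.

The next theorem uses that the ground field has characteristic zero. See also \cite{Mc}.

\begin{thm}[\cite{KM17,KM19}]\label{thm:KM}
For each $i\in I$, there is a word $\bb^i$ of content $\delta$ that begins with $0$, ends with $i$, and whose nonempty proper initial segments have real affine roots as contents, such that the following hold for all $n$.
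\begin{enumerate}
\item The sum of the modules $C_ne(\bb^{i_1}\cdots\bb^{i_n})$ is a projective generator for $C_n$.
\item Its endomorphism algebra is the affine zigzag algebra of rank $n$. In particular, fix $r\in I$, and work modulo the morphisms that factor through a summand with some $i_k\neq r$. Then the endomorphism algebra of $C_ne(\bb^r\cdots\bb^r)$ is generated by elements $z_1,\dots,z_n$ and $\sigma_1,\dots,\sigma_{n-1}$ that satisfy the relations of $\C[z_1,\dots,z_n]\rtimes\Sy_n$. Every dot on the $k$-th block equals $z_k$. The element $\sigma_k$ is a linear combination, independent of $k$ and $n$, of the identity and the diagram $\tau_k$ that crosses the $k$-th block with the next one.
\end{enumerate}
\end{thm}

The second assertion of (2) holds because the degree two loop at the vertex $r$ of the zigzag algebra factors through a neighbor of $r$ in $I$. This is where we use that $\g$ has rank at least two.

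\subsection{Simple modules in a 2-representation}
Suppose that $\U$ acts on the graded projective modules over a finite-dimensional graded algebra $A$. By biadjointness, the action extends to all finite-dimensional modules by exact functors. We consider simple modules up to shift. For a simple module $L$, let $\tilde e_iL$ and $\tilde f_iL$ be the heads of $E_iL$ and $F_iL$.

\begin{prop}[{\cite[Proposition 5.20]{CR}, \cite[Section 5]{Ro}}]\label{prop:CR}
The modules $\tilde e_iL$ and $\tilde f_iL$ are simple or zero, and the operators $\tilde e_i$ and $\tilde f_i$ are mutually inverse where they are nonzero. If $d$ is maximal with $E_i^dL\neq0$, then $E_i^{(d)}L\cong\tilde e_i^dL$, and likewise for $F_i$. The classes of the simple modules form a perfect basis, in the sense of \cite{BK}, of the complexified Grothendieck group of ungraded modules.
\end{prop}

We need the following consequence. Suppose that a linear combination $\xi$ of classes of simple modules is $i$-extremal, say with $e_i\xi=0$. Then every $L$ in the support of $\xi$ has $E_iL=0$. Otherwise, take the largest $d$ that occurs on the support; then $e_i^{(d)}\xi$ is a nonzero combination of distinct simple classes. It follows that $\Theta_i$ maps the support of $\xi$ bijectively to the support of $\Theta_i\xi$. By induction,
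\begin{equation}\label{eq:support}
\text{if $\xi$ is extremal, then $[L]$ is extremal for every $L$ in the support of $\xi$.}
\end{equation}

\section{The Kirillov--Reshetikhin category}\label{sec:main}
\subsection{An intermediate 2-category \texorpdfstring{$\U^\lambda$}{U lambda}}\label{subsec:inter}
From now on, fix $r\in I$ and $\ell\geq1$. Put $\lambda=\ell\varpi_r$ and $\Pi=\Pi(\lambda)$. Every $\mu\in\Pi$ has $|\mu|\leq|\lambda|$, with equality only for $\mu\in\We\lambda$. We have $\lambda+\gamma\notin\Pi$ for $\gamma\in Q_+\setminus\{0\}$, and $\lambda-\alpha_i\notin\Pi$ for $i\in\hat I\setminus\{r\}$. Put
\[\Lambda=\C[y_1,\dots,y_\ell]^{\Sy_\ell},\qquad p(u)=\prod_{k=1}^\ell(u-y_k),\qquad\deg y_k=2.\]
Since $\sum_ic_ia_{ij}=0$, property (U4) shows that the series $\B_\delta(u)=\prod_{i\in\hat I}\B_i(u)^{c_i}$ slides freely through every strand.

\begin{defn}
Let $\U^\lambda$ be the quotient of $\U$ by the 2-ideal generated by the identities of the $\1_\mu$ with $\mu\notin\Pi$ and by the coefficients of $\B_\delta(u)-1$. Let $\He$ be the monoidal category $\1_\lambda\U^\lambda\1_\lambda$.
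\end{defn}

\begin{thm}\label{thm:nondeg}
There is an isomorphism $\Lambda\simeq\End_\He(\1_\lambda)$ that sends $p(u)$ to $\B_r(u)$.
\end{thm}

In $\U^\lambda$, we have $E_i\1_\lambda=0$ for $i\in I$. By (U2), $\B_i(u)$ is then a monic polynomial of degree $\lambda_i$. So $\B_i=1$ for $i\in I\setminus\{r\}$, and $\B_0=\B_r^{-c_r}$. This gives a surjection $\Lambda\to\End_\He(\1_\lambda)$. We prove that it is injective by constructing a 2-representation of $\U^\lambda$.

\subsection{Nondegeneracy}\label{subsec:nondeg}
We use the universal construction of \cite{BHMV} to categorify an extremal weight vector. The crystal of $\U$ is studied in \cite{Lee}, which may overlap with this subsection; we use nothing from there.

Let $\mu=\ell\nu$ with $\nu\in\We\varpi_r$. By (U2), there is a graded homomorphism
\[\chi_\mu:\End_\U(\1_\mu)\to\Lambda,\qquad\B_i(u)\mapsto p(u)^{\nu_i}.\]
It is surjective, because some $\nu_i$ is nonzero and we are in characteristic zero. It sends $\B_\delta$ to $1$.

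\begin{defn}
Let $X$ and $Y$ be 1-morphisms of $\U$ with source $\mu$. A 2-morphism $f:X\to Y$ is \emph{negligible} if $\chi_\mu(g'\circ Zf\circ g)=0$ for every 1-morphism $Z$ and all $g:\1_\mu\to ZX$ and $g':ZY\to\1_\mu$. Let $\X(\mu)$ be the quotient of $\U\1_\mu$ by the negligible 2-morphisms, and let $v_\mu$ be the image of $\1_\mu$.
\end{defn}

The negligible 2-morphisms form an ideal that is stable under left multiplication, so $\X(\mu)$ is a 2-representation. For $f\in\End(\1_\mu)$, we have $g'\circ Zf\circ g=f\circ g'\circ g$. So $f$ is negligible exactly when $\chi_\mu(f)=0$, and $\End(v_\mu)=\Lambda$.

\begin{lem}\label{lem:base}
The object $v_\mu$ is $i$-extremal for every $i\in\hat I$.
\end{lem}
\begin{proof}
Suppose that $\mu_i\geq0$; the other case is symmetric. By adjunction, any composite $\1_\mu\to ZE_i\1_\mu\to\1_\mu$ can be written as
\[\1_\mu\longrightarrow F_iE_i\1_\mu\xrightarrow{\ \phi E_i\ }F_iE_i\1_\mu\longrightarrow\1_\mu,\]
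where the outer maps are the unit and counit and $\phi$ is an endomorphism of $F_i$. By (U3) and (U4), $\phi$ is a polynomial in the dot with coefficients in the bubbles of the region $\mu$. So the composite lies in the ideal generated by the coefficients of negative powers of $u$ in $\B_i(u)$. These are killed by $\chi_\mu$, because $p^{\nu_i}$ is a polynomial. So the identity of $E_i\1_\mu$ is negligible.
\end{proof}

\begin{lem}\label{lem:transport}
Let $X$ be a 1-morphism with source $s_i\mu$. If $Xv_{s_i\mu}=0$ in $\X(s_i\mu)$, then $X\Theta_iv_\mu=0$ in $\X(\mu)$.
\end{lem}
\begin{proof}
Put $v'=v_{s_i\mu}$ and $\nu'=s_i\nu$. The object $Y=\Theta_iv'\in\X(s_i\mu)$ has weight $\mu$, and $\Theta_iY\cong v'$ by Lemma \ref{lem:base}. In particular, $\Lambda=\End(v')$ acts faithfully on $Y$.

We claim that $\End_\U(\1_\mu)$ acts on $Y$ through $\chi_\mu$. By (U5), the product of the $u-x_k$ over the $\ell|\nu'_i|$ strands of $\Theta_i$ divides $p^{|\nu_i'|}$. The degrees agree, so the two are equal. By (U4), the series $\B_j$ then acts on $Y$ as
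\[p^{\nu'_j-a_{ji}\nu'_i}=p^{\nu_j}.\]
This proves the claim.

Now let $b\in\End_\U(\1_\mu)$ factor through $ZX\Theta_i\1_\mu$ for some $Z$. Its action on $Y$ factors through $ZX\Theta_iY\cong ZXv'=0$. So $\chi_\mu(b)=0$, and the identity of $X\Theta_i\1_\mu$ is negligible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nondeg}]
We show by induction on $m$, for all $\mu\in\We\lambda$ at once, that $\Theta_{i_m}\cdots\Theta_{i_1}v_\mu$ is $j$-extremal for all $j$. The case $m=0$ is Lemma \ref{lem:base}. For the inductive step, apply Lemma \ref{lem:transport} with $i=i_1$ and with $X$ the product of $E_j$ or $F_j$ and $\Theta_{i_m}\cdots\Theta_{i_2}$.

So $[v_\lambda]\in G(\X(\lambda))$ is extremal. By Lemma \ref{lem:hull}, a word in the $E_i$ and $F_i$ applied to $v_\lambda$ has class zero, and hence is zero, unless its weight lies in $\Pi$. The series $\B_\delta$ acts as $1$ on $v_\lambda$, and hence on every object. So $\X(\lambda)$ is a 2-representation of $\U^\lambda$. The composite $\Lambda\to\End_\He(\1_\lambda)\to\End(v_\lambda)=\Lambda$ is the identity.
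\end{proof}

\subsection{The monoidal category \texorpdfstring{$\He$}{H}}\label{subsec:H}
We now work in $\U^\lambda$. Let $\He^+\subset\He$ be the full monoidal subcategory $\add\{E_\ba\1_\lambda\}$, where $\ba$ runs over the words of weight zero.

\begin{lem}\label{lem:D}
There is an object $D\in\He^+$ that is invertible in $\He$ and is a summand of a nonempty $E$-word, with the following property. For every 1-morphism $Z$ with source $\lambda$ and all large $m$, the 1-morphism $ZD^m$ lies in $\add\{E\text{-words}\}$.
\end{lem}
\begin{proof}
For $\mu\in\We\lambda$, the 1-morphism $\1_\mu$ is $i$-extremal for all $i$, because weights of norm greater than $|\lambda|$ have been killed. So each $\Theta_i\1_\mu$ is invertible. Start at $\lambda$ and apply $\Theta_0=E_0^{(\ell c_r)}$. Then, as long as the current weight $\mu$ is not dominant, choose $i\in I$ with $\mu_i<0$ and apply $\Theta_i=E_i^{(-\mu_i)}$. This process ends at $\lambda$, and its last step is necessarily $E_r^{(\ell)}$. Let $D=E_r^{(\ell)}D'$ be the resulting product.

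The class of $Z$ with the stated property contains $\1_\lambda$. It is closed under sums, summands and left multiplication by the $E_i$. It remains to treat left multiplication by $F_i$, and for this it suffices to show that $F_iE_\ba D\in\add\{E\text{-words}\}$. By (U1), $F_iE_\ba D$ is a summand of a sum of shifts of $E_\ba F_iD$ and of $E$-words times $D$. We have $F_iD=0$ for $i\neq r$, since $\lambda-\alpha_i\notin\Pi$. Finally, $F_rD\cong E_r^{(\ell-1)}D'$ by (U5).
\end{proof}

Write $\bb^r=(b_1,\dots,b_h)$, so that $b_1=0$ and $b_h=r$. Put $V=E_{\bb^r}\1_\lambda\in\He^+$.

\begin{prop}\label{prop:H}
The following hold.
\begin{enumerate}
\item We have $\He^+=\add\{V^n\mid n\geq0\}$, and $\Hom(V^m,V^n)=0$ for $m\neq n$. All dots on $V$ are equal to one element $z$.
\item The left and right actions of $\Lambda$ on any object of $\He$ agree.
\item The algebra $\End(V^n)$ is a quotient of
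\[\mathsf H_n=\Big(\Lambda[z_1,\dots,z_n]\big/\big(p(z_1),\dots,p(z_n)\big)\Big)\rtimes\Sy_n,\]
compatibly with the monoidal product.
\item Every object of $\He$ lies in $D^{-m}\He^+$ for all large $m$.
\end{enumerate}
\end{prop}
\begin{proof}
If $\ba$ is bad, then $E_\ba\1_\lambda$ passes through a weight outside $\Pi$, so it vanishes. So $R(n\delta)$ acts on the $E$-words of content $n\delta$ through $C_n$. For $j\neq r$, the 1-morphism $E_{\bb^j}\1_\lambda$ passes through $\lambda-\alpha_j\notin\Pi$, so it also vanishes. Now (1) follows from Theorem \ref{thm:KM} and (U3).

All dots on $V$ are equal, and $\bb^r$ has weight zero. So (U4) shows that the series $\B_i(u)$ is the same on the two sides of $V$. This proves (2) for $\He^+$, and hence for $D^{-1}$. By Lemma \ref{lem:D}, every object of $\He$ is of the form $YD^{-m}$ with $Y\in\He^+$, so (2) holds in general.

By (U5), the polynomial $p(u)$ is divisible by $(u-x_1)\cdots(u-x_m)$ on $F_r^m\1_\lambda$. Taking adjoints gives
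\begin{equation}\label{eq:divides}
(u-x_1)\cdots(u-x_m)\ \text{ divides }\ p(u)\ \text{ on }\ \1_\lambda E_r^m.
\end{equation}
The leftmost strand of $V$ has color $r$, so $p(z)=0$. Together with Theorem \ref{thm:KM} and (U3), this proves (3).

By (3), the block transposition $V^mV^n\to V^nV^m$ is an isomorphism that is natural in both factors. So any two objects of $\He^+$ commute up to isomorphism. If $Z=YD^{-m}$ with $Y\in\He^+$, then $D^mZ\cong YD^mD^{-m}\cong Y$. This proves (4).
\end{proof}

\subsection{The fiber functor}\label{subsec:fiber}
To define a functor on $\He$, we need to control the kernel of $\mathsf H_n\to\End(V^n)$. We do this at the generic point of $\Lambda$.

Let $\K=\C(y_1,\dots,y_\ell)$. Let $\He_\K$ be obtained from $\He$ by forgetting the grading and tensoring Hom spaces with $\K$ over $\Lambda$. It is monoidal by Proposition \ref{prop:H}(2). By Theorem \ref{thm:nondeg}, the endomorphism ring of its unit is $\K$. Since $p(z)=0$, we have a decomposition $V=V_1\oplus\dots\oplus V_\ell$ in $\He_\K$, where $z$ acts on $V_k$ by $y_k$. For a sequence $\bk=(k_1,\dots,k_n)$, write $V_\bk$ for the corresponding summand of $V^n$, and $e_\bk\in\K\otimes_\Lambda\mathsf H_n$ for its idempotent.

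\begin{lem}\label{lem:generic}
Each $V_k$ is invertible. There is a sign $\varepsilon$ such that $\sigma_1$ acts on $V_kV_k$ by $\varepsilon$ for every $k$.
\end{lem}
\begin{proof}
By Theorem \ref{thm:KM}, $\sigma_1=\varepsilon+\varepsilon'\tau_1$ for some $\varepsilon,\varepsilon'\in\C$. We first show that $\tau_1$ vanishes on $V_kV_k$.

The diagram $\tau_1$ is a square grid of $h^2$ crossings. Cutting the grid along a diagonal factors $\tau_1$ through a KLR diagram
\[\phi:V^2\to T,\qquad T=E_{b_h}^2\cdots E_{b_2}^2E_{b_1}^2\1_\lambda.\]
Let $\phi_k$ be the restriction of $\phi$ to $V_kV_k$. Let $R$ be the commutative subalgebra of $\End(T)$ generated by $\K$ and the dots, and let $J\subset R$ be the annihilator of $\phi_k$. Let $f(u)=(u-x)(u-x')$, where $x$ and $x'$ are the dots on the two leftmost strands of $T$. These strands have color $r$.

Symmetric polynomials in the dots of color $r$ are central in the KLR algebra, and every dot acts on $V_kV_k$ by $y_k$. So, over $R/J$, the product of $u-x''$ over all $2c_r$ dots $x''$ of color $r$ on $T$ equals $(u-y_k)^{2c_r}$. Hence $f$ divides $(u-y_k)^{2c_r}$ over $R/J$. By \eqref{eq:divides}, $f$ also divides $p$. The roots of $p$ are distinct, so $u-y_k$ is a $\K[u]$-linear combination of $p$ and $(u-y_k)^{2c_r}$. Thus the monic quadratic $f$ divides $u-y_k$ over $R/J$. This forces $J=R$, so $\phi_k=0$.

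We have shown that $\sigma_1$ acts on $V_kV_k$ by the scalar $\varepsilon$. Any $V_\bk$ is isomorphic to one for which $\bk$ is weakly increasing. In that case, $\End(V_\bk)$ is spanned by the permutations that fix $\bk$, and these are products of simple transpositions that act by scalars. So $\End(V_\bk)$ is $\K$ or $0$ for every $\bk$.

The invertible object $D$ has endomorphism ring $\K$, and it is a summand of a sum of objects $V_\bk$ with $\bk$ nonempty. So $D\cong V_\bk$ for one such $\bk$. Since the $V_k$ commute up to isomorphism, $V_{k_1}$ is invertible. The action of $\Sy_\ell$ on $\K$ induces semilinear monoidal autoequivalences of $\He_\K$ that permute the $V_k$ transitively. So all the $V_k$ are invertible. In particular, $V_kV_k\neq0$, and $\sigma_1^2=1$ gives $\varepsilon=\pm1$.
\end{proof}

Multiplying all the $\sigma_k$ by $\varepsilon$ preserves the relations of $\mathsf H_n$. So we may assume that $\varepsilon=1$.

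\begin{thm}\label{thm:fiber}
There is a graded monoidal functor $M:\He\to\Vect$ such that $M(V)=\C[z]/(z^\ell)$, with $z$ acting by multiplication.
\end{thm}
\begin{proof}
Let $N=\Lambda[z]/(p(z))$, which is a free $\Lambda$-module. The algebra $\mathsf H_n$ acts on $N^{\otimes n}$, where the tensor product is over $\Lambda$ and $\Sy_n$ permutes the factors. We claim that this action factors through $\End(V^n)$.

Over $\K$, the module $N$ is a sum of $\ell$ eigenlines for $z$, and $\K\otimes_\Lambda\mathsf H_n$ has the basis $\{we_\bk\}$, where $w\in\Sy_n$. Consider its two actions, on $V^n\in\He_\K$ and on $\K\otimes_\Lambda N^{\otimes n}$. In each of them, $we_\bk$ is an isomorphism from the summand indexed by $\bk$ to the summand indexed by $w\bk$. These summands are nonzero, and the isomorphism depends only on the pair $(\bk,w\bk)$. For $V^n$, both statements follow from Lemma \ref{lem:generic}. So the two actions have the same kernel, namely the span of the elements $(w-w')e_\bk$ with $w\bk=w'\bk$. An element of $\mathsf H_n$ that vanishes in $\End(V^n)$ therefore kills $\K\otimes_\Lambda N^{\otimes n}$. Since $N^{\otimes n}$ is torsion-free, the claim follows.

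By Proposition \ref{prop:H}, the assignment $V^n\mapsto N^{\otimes n}$ now defines a monoidal functor from $\He^+$ to finitely generated graded projective $\Lambda$-modules. The image of $D$ has rank one, because $D\cong V_\bk$ over $\K$. Composing with the augmentation $\Lambda\to\C$ gives a monoidal functor $M^+:\He^+\to\Vect$, for which $M^+(V)=\C[z]/(z^\ell)$ and $M^+(D)$ is a line.

It remains to extend $M^+$ to $\He$. By Proposition \ref{prop:H}(4), the right $\He^+$-module category $\He$ is the increasing union of the subcategories $D^{-m}\He^+$. Each of these is free of rank one, and each inclusion corresponds to left multiplication by $D$. Regard $\Vect$ as a left $\He^+$-module category through $M^+$. Then $\He\otimes_{\He^+}\Vect$ is the colimit of a sequence of copies of $\Vect$ whose transition functors tensor with the line $M^+(D)$. So $\He\otimes_{\He^+}\Vect\simeq\Vect$. The left action of $\He$ on this category is a monoidal functor $M:\He\to\Vect$, and it extends $M^+$.
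\end{proof}

\subsection{The 2-representation \texorpdfstring{$\W^{r,\ell}$}{W}}\label{subsec:W}
For a 1-morphism $X$ of $\U^\lambda$, let $X^*$ denote its right adjoint. If $X$ and $Y$ are 1-morphisms from $\lambda$ to $\mu$, then $X^*Y\in\He$. The counits give composition maps $(X^*Y)(Y^*Z)\to X^*Z$, and the units give identities $\1_\lambda\to X^*X$. So $\U^\lambda\1_\lambda$ is enriched in $\He$. Left multiplication by a 1-morphism $U$ is an enriched functor, through the unit $X^*Y\to X^*U^*UY$, and 2-morphisms give enriched natural transformations. All of this structure can be transported along the monoidal functor $M$.

\begin{defn}
Let $\W=\W^{r,\ell}$ be the idempotent completion of the category with an object $Xv$ for each 1-morphism $X$ of $\U^\lambda$ with source $\lambda$, and with
\[\Hom_\W(Xv,Yv)=M(X^*Y)\]
when $X$ and $Y$ have the same target. We write $v$ for $\1_\lambda v$.
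\end{defn}

We summarize the structure of $\W$.
\begin{itemize}
\item It is a 2-representation of $\U^\lambda$, and hence of $\U$. Its weights lie in $\Pi$.
\item Its Hom spaces are finite-dimensional, and $\End(v)=\C$. In particular, $\B_r(u)$ acts on $v$ as $u^\ell$.
\item For $Z\in\He$, we have $\Hom(v,Zv)=M(Z)$ and $\Hom(Zv,v)=M(Z^*)$. A monoidal functor preserves duals. So composition is a perfect pairing between these spaces, and the identity of $Zv$ is the sum of the composites through $v$ given by dual bases. Thus $Zv\cong M(Z)\otimes v$, and $\W_\lambda=\add\{v\}$.
\item We have $Dv\cong v$. By Lemma \ref{lem:D}, $\W=\add\{E_\ba v\}$.
\end{itemize}

\subsection{Identification of \texorpdfstring{$K_0$}{K0}}\label{subsec:K0}
Put $G=G(\W)$ and $\xi=[v]$. Define a bilinear form on $G$ by $([X],[Y])=\dim\Hom(X,Y)$. The operators $e_i$ and $f_i$ are adjoint for this form on both sides. Put
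\[Y=E_{b_{h-1}}\cdots E_{b_1}v,\]
so that $Y$ has weight $\lambda-\alpha_r$ and $E_rY=Vv$. The next proposition is the only place where we use that $z$ acts on $M(V)$ by a single Jordan block.

\begin{prop}\label{prop:key}
We have $Y\cong F_rv$. Consequently, $(f_r\otimes t)\xi=af_r\xi$ for some $a\in\C^\times$.
\end{prop}
\begin{proof}
Since $E_rF_rv$ is a sum of $\ell$ shifts of $v$, the algebra $\End(F_rv)$ has dimension $\ell$. For $\phi\in\End(F_rv)$, let $\tr(\phi)\in\C$ be the composite
\[v\longrightarrow E_rF_rv\xrightarrow{\ E_r\phi\ }E_rF_rv\longrightarrow v.\]
By (U2), $\tr(x^n)$ is a nonzero multiple of the coefficient of $u^{-n-1}$ in $u^{-\ell}$. So it is nonzero exactly when $n=\ell-1$. We also have $x^\ell=0$ by (U5). Hence $\End(F_rv)=\C[x]/(x^\ell)$.

The two adjunctions give
\[\Hom(F_rv,Y)\simeq\Hom(v,Vv)=M(V),\qquad\Hom(Y,F_rv)\simeq\Hom(Vv,v)=M(V)^*.\]
Under the first isomorphism, precomposition with $x$ becomes multiplication by $z$. The pairing $\tr(g\circ f)$ becomes the perfect pairing between $M(V)^*$ and $M(V)$. Let $f$ correspond to $1\in\C[z]/(z^\ell)$, and let $g$ be a homogeneous functional that is nonzero on $z^{\ell-1}$. Then $\tr(g\circ f\circ x^{\ell-1})\neq0$, so $g\circ f$ is invertible. Thus $F_rv$ is a summand of a shift of $Y$.

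It now suffices to show that $\dim\End(Y)=\ell$. The letters $b_2,\dots,b_{h-1}$ lie in $I$, so the corresponding $e_i$ kill $\xi$. Hence
\[[Y]=e\,\xi,\qquad e=[e_{b_{h-1}},[\cdots[e_{b_2},e_0]\cdots]].\]
Each initial segment of $\bb^r$ that occurs here has a real root as its content. So each bracket is, up to sign, the action of one of the automorphisms $\tilde s_i$. Therefore $e$ is a nonzero multiple of $f_r\otimes t$. For the same reason, if $e^*$ denotes the image of $e$ under the anti-involution that exchanges the $e_i$ and $f_i$, then $[e,e^*]=-h_r$. We have $e^*\xi=0$, because $\lambda+\alpha_r\notin\Pi$. So
\[\dim\End(Y)=(e\xi,e\xi)=(\xi,e^*e\xi)=(\xi,h_r\xi)=\ell.\qedhere\]
\end{proof}

Let $G'\subset G$ be the span of the classes $[E_\ba v]$.

\begin{lem}\label{lem:bound}
The space $G'$ is an $L\g$-submodule of $G$. We have $\dim G'\leq\dim W^{r,\ell}$ and $G'_{\lambda-\alpha_r}=\C f_r\xi$.
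\end{lem}
\begin{proof}
We have $f_i\xi=0$ for $i\neq r$, and $f_r\xi=[Y]\in G'$. By the commutation relations, $G'$ is stable under all the $f_i$. So it is a submodule. The $e_i$ lie in $\g[t]$, so $G'=U(\g[t])\xi$.

Twist the action of $\g[t]$ by the translation of $t$ that turns the relation of Proposition \ref{prop:key} into $(f_r\otimes t)\xi=0$. Since the weights lie in $\Pi$, the vector $\xi$ is killed by $\mathfrak n^+[t]$, by $f_r^{\ell+1}$, and by $f_i\otimes t^m$ for $i\in I\setminus\{r\}$ and $m\geq0$. In particular, $(h_i\otimes t^m)\xi=e_i(f_i\otimes t^m)\xi$ for all $i\in I$. This vanishes for $i\neq r$, and also for $i=r$ and $m=1$. The relation $[h_r\otimes t,f_r\otimes t^m]=-2f_r\otimes t^{m+1}$ then shows by induction that $(f_r\otimes t^m)\xi=0$ for all $m\geq1$. So $(h_r\otimes t^m)\xi=0$ for all $m\geq1$ as well. The dimension bound follows from Proposition \ref{prop:KR}(2). The last claim follows from the PBW theorem.
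\end{proof}

\begin{cor}\label{cor:finite}
The category $\W$ has finitely many indecomposable objects up to shift. It is therefore equivalent to the category of finitely generated graded projective modules over a finite-dimensional graded algebra $A^{r,\ell}$.
\end{cor}
\begin{proof}
Choose finitely many objects $E_\ba v$ whose classes span $G'$. The class of any other $E_\bb v$ is a linear combination of these classes. So, up to shift, each indecomposable summand of $E_\bb v$ occurs in one of the chosen objects. Now use that $\W=\add\{E_\ba v\}$, and take $A^{r,\ell}$ to be the endomorphism algebra of the sum of the indecomposables.
\end{proof}

We still have to show that passing to summands creates no classes outside $G'$. Let $G^\vee$ be the complexified Grothendieck group of finite-dimensional ungraded $A^{r,\ell}$-modules. The form $\dim\Hom$ is a perfect pairing between $G$ and $G^\vee$, for which $e_i$ and $f_i$ are adjoint.

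\begin{lem}\label{lem:extsimple}
Let $L$ be a simple $A^{r,\ell}$-module of weight $\mu$. If $[L]\in G^\vee$ is extremal, then $\mu\in\We\lambda$.
\end{lem}
\begin{proof}
There is a word $\ba$ with $\Hom(E_\ba v,L)\neq0$. So $E_\ba^*L$ is a nonzero module of weight $\lambda$, and its class is a nonzero element of $U(L\g)[L]$. By Lemma \ref{lem:hull}, $\lambda\in\Pi(\mu)$, so $|\lambda|\leq|\mu|$. Since $\mu\in\Pi$, this forces $\mu\in\We\lambda$.
\end{proof}

\begin{thm}\label{thm:main}
The $U_q(L\g)$-module $\mathbb F\otimes K_0(\W^{r,\ell})$ is isomorphic to a KR module $W^{r,\ell}$.
\end{thm}
\begin{proof}
We first show that $G'=G$. The annihilator $G''\subset G^\vee$ of $G'$ is an $L\g$-submodule. We have $G''_\lambda=0$, since $G_\lambda=\C\xi$. Suppose that $G''\neq0$. Choose a nonzero weight vector $\zeta\in G''$ whose weight $\mu$ has maximal norm. If $\mu_i\geq0$, then $|\mu+\alpha_i|>|\mu|$, so $e_i\zeta=0$. If $\mu_i\leq0$, then $f_i\zeta=0$ for the same reason. The same argument applies to each vector $\Theta_{i_m}\cdots\Theta_{i_1}\zeta$, so $\zeta$ is extremal. By \eqref{eq:support} and Lemma \ref{lem:extsimple}, $\mu\in\We\lambda$. The weights of $G''$ form a $\We$-stable set, so $G''_\lambda\neq0$. This is a contradiction, so $G'=G$.

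The module $\mathbb F\otimes K_0(\W)$ has the same weight multiplicities as $G$. It has a composition factor of highest weight $\lambda$. By Lemma \ref{lem:bound}, this factor has dimension at most one in weight $\lambda-\alpha_r$. So it is a KR module $W^{r,\ell}$, by Proposition \ref{prop:KR}(1). Finally, Lemma \ref{lem:bound} gives $\dim G\leq\dim W^{r,\ell}$, so there are no other composition factors.
\end{proof}

\section{Applications to bases and crystals}\label{sec:bases}
Let $B^{r,\ell}$ be the set of simple $A^{r,\ell}$-modules, with the operators $\tilde e_i$ and $\tilde f_i$ of Proposition \ref{prop:CR}. For $J\subsetneq\hat I$, let $\g_J$ be the semisimple Lie algebra generated by the $e_j$ and $f_j$ with $j\in J$.

\begin{thm}\label{thm:crystal}
The following hold for every $r\in I$ and $\ell\geq1$.
\begin{enumerate}
\item The module $W^{r,\ell}$ of Theorem \ref{thm:main} has a basis of weight vectors in which the matrix entries of $E_i^{(n)}$ and $F_i^{(n)}$ lie in $\N[q,q^{-1}]$ for all $i\in\hat I$ and $n\in\N$.
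\item For every $J\subsetneq\hat I$, the $J$-crystal $B^{r,\ell}$ is isomorphic to the Kashiwara crystal of the restriction of $W^{r,\ell}$ to $U_q(\g_J)$.
\item The crystal $B^{r,\ell}$ is connected.
\end{enumerate}
\end{thm}
\begin{proof}
For (1), take the classes of the indecomposable objects of $\W$. The divided powers are functors on $\W$, so their matrix entries are graded multiplicities.

For (2), the simple modules form a perfect basis of $G^\vee$ by Proposition \ref{prop:CR}. By \cite[Theorem 5.37]{BK}, the crystal of a perfect basis of a finite-dimensional $\g_J$-module depends only on the module, and so it is the Kashiwara crystal. By Theorem \ref{thm:main}, $G^\vee$ has the same character as $W^{r,\ell}$.

For (3), fix a connected component, and choose $L$ in it whose weight $\mu$ has maximal norm. If $\mu_i\geq0$, then $\tilde e_iL=0$, so $E_iL=0$. In that case $\Theta_iL\cong\tilde f_i^{\mu_i}L$ lies in the same component, and its weight has the same norm. The case $\mu_i\leq0$ is symmetric. So $[L]$ is extremal, and $\mu\in\We\lambda$ by Lemma \ref{lem:extsimple}. Applying suitable $\Theta_i$, we see that the component contains a simple module of weight $\lambda$. There is only one such module.
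\end{proof}

At certain nodes, the algebra $A^{r,\ell}$ can be identified with a familiar one.

\begin{cor}
Suppose that $c_r=1$. Then the categorical action of $\g$ on the finite-dimensional modules over the cyclotomic KLR algebra of $\g$ with highest weight $\ell\varpi_r$ extends to a categorical action of the affine Kac--Moody algebra at level zero.
\end{cor}
\begin{proof}
In this case, $W^{r,\ell}$ is simple over $U_q(\g)$ \cite{Ch}. So $G^\vee$ is a simple $\g$-module. The highest weight category of $A^{r,\ell}$-modules is the category of vector spaces, and the dots are nilpotent. By \cite[Proposition 3.2]{LW}, the category of $A^{r,\ell}$-modules is then strongly $\g$-equivariantly equivalent to the module category of the cyclotomic KLR algebra.
\end{proof}

\begin{rem}
If $A^{r,\ell}$ is graded Morita equivalent to a nonnegatively graded algebra with semisimple degree zero part, then the basis of Theorem \ref{thm:crystal}(1) is almost orthonormal for the graded Hom form. We expect this to be true, and it would be the natural route from Theorem \ref{thm:crystal} to the conjecture of \cite{HKOTY}. We have not proved it.
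\end{rem}

\end{document}
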